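\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bS}{{\mathbf S}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\title{Classical Solutions of the Weyl Problem with Nonnegative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every real analytic metric of nonnegative curvature on the two-sphere is shown to have a $C^{2,\gamma}$ isometric embedding in $\R^3$, with an exponent that cannot be chosen independently of the metric. A smooth metric is found whose curvature is positive except at one point and which has no $C^2$ isometric immersion. The main tool is a partial Legendre transform, which reduces both questions to equations of the form $w_{yy}+f\,w_{pp}=0$ with $f\geq0$.
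\end{abstract}

\section{Introduction}

This paper is concerned with the regularity of closed convex surfaces with a prescribed metric. Let $g$ be a smooth metric on $S^2$ with Gauss curvature $K\geq0$. The Weyl problem asks for an embedding
\begin{equation}\label{weyl}
X:S^2\to\R^3,\qquad dX\cdot dX=g.
\end{equation}
When $K>0$, a smooth solution was found by Nirenberg \cite{N} and Pogorelov \cite{P}. When $K\geq0$, Guan and Li \cite{GL} and Hong and Zuily \cite{HZ} found a convex solution of class $C^{1,1}$. The convex solution is unique up to congruence, and from now on $X$ denotes it. The question of when it is a classical solution, of class $C^2$ or $C^{2,\gamma}$, goes back to \cite{GL}; see also \cite{J}. To our knowledge, it has remained open whether $X$ is always $C^2$, both for smooth and for analytic metrics. We show that the two cases have opposite answers.

\medskip
We say that $g$ is \emph{of type $m$} if the restriction of $K$ to every geodesic vanishes to order at most $m$ at every point. This allows $K$ to vanish along curves. An analytic metric need not be of finite type, since $K$ may vanish along a closed geodesic.

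\begin{theo}\label{main}
Consider the problem (\ref{weyl}) for smooth metrics $g$ on $S^2$ with $K\geq0$.

{\rm (a)} If $g$ is real analytic, then $X\in C^{2,\gamma}$ for some $\gamma>0$. If $g$ is smooth and of type $m$, then $X\in C^{2,\gamma}$ for every $0<\gamma<2/(m+2)$.

{\rm (b)} For every sufficiently large even $m$ there is a real analytic metric of type $m$, with $K>0$ except at one point, such that $X\notin C^{2,\gamma}$ for every $\gamma>2/m$.

{\rm (c)} There is a smooth metric, with $K>0$ except at one point, which admits no $C^2$ isometric immersion in $\R^3$.
\end{theo}

Thus the $C^{1,1}$ regularity of \cite{GL,HZ} is optimal for smooth metrics. For type $m$, we leave open where the best exponent lies between $2/(m+2)$ and $2/m$.

\medskip
The proof runs as follows. Locally the surface is the graph of a convex function $u$ with $\det D^2u=f\geq0$. The partial Legendre transform $u^*(p,y)=xp-u$, where $p=u_x$, satisfies
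\begin{equation}\label{plt}
u^*_p=x,\qquad u^*_{pp}=1/u_{xx},\qquad u^*_{yy}+f\,u^*_{pp}=0.
\end{equation}
If $f$ depends only on $y$, this equation is linear, and every $p$-derivative of $u^*$ solves it too. Rubin \cite{R}, building on Daskalopoulos and Savin \cite{DS}, used this fact, together with barriers and a perturbation argument, to analyze the Guillemin boundary problem near an edge, where $f\sim1/y$. We take the idea from there and apply it where $f$ vanishes.

\smallskip
For part (a), we measure the oscillation of the second fundamental form on small caps and argue by scaling, in the manner of Simon \cite{Si}. The geometry of the caps comes from Caffarelli's method for doubling measures \cite{C}. We take the transform in a direction in which the second fundamental form oscillates. The rescaled right-hand side then loses its dependence on that direction, and the limit equation is
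\begin{equation}\label{model}
w_{yy}+P(y)\,w_{pp}=0,
\end{equation}
with $P\geq0$ a polynomial. Two Liouville theorems for (\ref{model}) finish the argument. No lower bound on either principal curvature is assumed.

\smallskip
For parts (b) and (c), we join two metrics by a path along which $K$ is comparable to $x^2+F(y)$ near its only zero. At one end of the path $u_{xx}(0)>0$, and at the other end $u_{xx}(0)=0$. Barriers for $u^*_p$ show that, if all the embeddings were regular, the condition $u_{xx}(0)>0$ would be both open and closed. In (c) the function $F$ is much flatter on one side of $0$ than on the other. The examples are therefore threshold solutions and are not explicit. This approach is suggested by the instability of the radial behavior found in \cite{DS} for $\det D^2u=|z|^\alpha$.

\medskip
Let us recall the closest earlier results. An analytic metric need not have a $C^3$ embedding, as an example of Iaia \cite{I} shows. Guan \cite{G} proved smoothness of $C^{1,1}$ solutions of the degenerate Monge-Amp\`ere equation when one principal curvature is bounded below and the right-hand side is comparable to a sum of even powers of the coordinates; see also Guan and Sawyer \cite{GS}. The results of \cite{DS} give $C^{2,\delta}$ regularity when the right-hand side behaves like a power of the distance to a point. Jiang \cite{J} obtained $C^{2,1}$ regularity of the embedding near a nondegenerate zero of $K$. In the negative direction, Nadirashvili and Yuan \cite{NY}, improving an example of Pogorelov, found a metric with $K\geq0$ and no local $C^2$ embedding, but their metric is only $C^{2,1}$. For smooth metrics with $K\geq 0$, local embeddings of every finite class exist by a theorem of Lin \cite{L}. The obstruction in (c) is therefore global.

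\medskip
In section 2 we derive the geometry of small caps from analyticity or finite type. In section 3 we prove the interior estimate for the second fundamental form which gives part (a). Section 4, which is independent of section 3, treats an isolated zero of $K$ and contains the proofs of parts (b) and (c).

\section{Consequences of Analyticity or Finite Type}

We use the following known results. The convex solution $X$ is an embedding onto the boundary of a convex body, and its $C^{1,1}$ norm stays bounded as $g$ varies in a compact family of smooth metrics with $K\geq0$ \cite{GL,HZ}. Isometric closed convex surfaces are congruent, and $X$ is smooth on $\{K>0\}$ \cite{P}. Constants $c,C>0$ are uniform over the family under consideration.

Over the tangent plane at any point, the surface is the graph of a convex function $u$ on a disc of fixed radius, with $u(0)=0$, $\nabla u(0)=0$, $|\nabla u|\leq\frac12$ and $0\leq D^2u\leq C$. If $k$ denotes $K$ in these coordinates, then
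\begin{equation}\label{ma}
\det D^2u=f:=k\,(1+|\nabla u|^2)^2 .
\end{equation}
The function $k$ is bounded in $C^{1,1}$. Since $K\geq0$ we have $|\nabla K|^2\leq CK$, so $\sqrt k$ and $\sqrt f$ are uniformly Lipschitz.

We also need three standard inequalities \cite{Gu}. Let $v$ be a convex $C^{1,1}$ function on a bounded convex set $S\subset\R^2$, and let $S^{(\sigma)}$ be the dilation of $S$ by $\sigma$ about its centroid. The gradient bound for convex functions gives
\begin{equation}\label{grad}
\int_{S^{(1/2)}}\det D^2v\leq C(\osc_Sv)^2/|S|.
\end{equation}
If $v=0$ on $\partial S$, Alexandroff's estimate and its affine invariant consequence are
\begin{align}
|v(z)|^2&\leq C\diam(S)\dist(z,\partial S)\int_S\det D^2v,\label{alex}\\
\sup|v|^2&\leq C|S|^2\sup\det D^2v.\label{alex2}
\end{align}
The constants in these three inequalities are absolute.

\medskip
In this section and the next, $g$ is analytic or of type $m$. Let $\bar K>0$ be the mean value of $K$, and solve $\Delta_g\phi=K-\bar K$. The metrics $g_\ep=e^{2\ep\phi}g$ have curvature
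$$K_\ep=e^{-2\ep\phi}\big((1-\ep)K+\ep\bar K\big),$$
which is positive for $0<\ep<1$. Their embeddings $X_\ep$ are smooth, and we shall estimate them uniformly for small $\ep>0$.

\begin{lem}\label{poly}
There is an integer $m$ such that, on each short geodesic arc of $g_\ep$ of length $L$, the function $K_\ep$ differs from a polynomial of degree at most $m$ in arclength by at most $CL\max K_\ep$. If $g$ is of type $m$, this integer may be used, and $\max K_\ep\geq cL^m$. The maxima are taken over the arc.
\end{lem}

\begin{proof}
Let $\kappa_j(\ep,e)$ be the $j$-th derivative of $K_\ep$ along the geodesic with initial velocity $e$. We claim that, for unit vectors $e$,
\begin{equation}\label{noether}
|\kappa_{m+1}|\leq C\sum_{j\leq m}|\kappa_j|.
\end{equation}
If $g$ is of type $m$, the sum is bounded below for small $\ep$, and the claim is clear. If $g$ is analytic, the $\kappa_j$ are analytic in $(\ep,e)$. The ring of analytic germs is Noetherian, so near each point some $\kappa_{n+1}$ is a combination of $\kappa_0,\dots,\kappa_n$ with analytic coefficients. Differentiating along the geodesic flow gives such a relation for every larger $n$ on the same neighborhood. Now (\ref{noether}) follows by compactness.

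Let $Q$ be the Taylor polynomial of degree $m$ at the start of the arc. By (\ref{noether}) and Gronwall's inequality,
$$|K_\ep-Q|\leq CL^{m+1}\sum_{j\leq m}|\kappa_j|\leq CL\sum_{j\leq m}L^j|\kappa_j|\leq CL\max_{[0,L]}|Q|.$$
Both assertions follow for small $L$.
\end{proof}

A \emph{section} of $u$ is a nonempty set $S=\{u<\ell\}$, with $\ell$ affine, which is compactly contained in the domain of $u$. Its \emph{depth} is $\max(\ell-u)$.

\begin{lem}\label{section}
There is $r_0>0$ with the following property. Let $S$ be a section of depth $t$ and diameter $L\leq r_0$, and put $f^*=\max_{\overline S}f$.

{\rm (i)} On each segment in $S$, $f$ differs from a polynomial of degree at most $m$ by at most $CLf^*$.

{\rm (ii)} $c\,t^2/|S|^2\leq f^*\leq Ct^2/|S|^2$.

{\rm (iii)} In affine coordinates in which $B_1\subset S\subset B_2$, the set $\{\ell-u\geq t/2\}$ is at distance at least $c$ from $\partial S$.
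\end{lem}

\begin{proof}
The lower bound in (ii) is (\ref{alex2}). It gives $t\leq CL^2\sqrt{f^*}$.

Join the points of the graph over the ends of a segment by a shortest geodesic, parametrized with constant speed on $[0,1]$. Its acceleration is $a\,(-\nabla u,1)$ for some function $a\geq0$. Along it,
$$(u-\ell)''=a(1+\nabla u\cdot\nabla\ell)\geq a/2.$$
So the geodesic lies over $\overline S$. Moreover, the function which vanishes at $0$ and $1$ and has second derivative $a$ is bounded by $2t$. The horizontal acceleration is at most $a/2$, so the projection of the geodesic stays within $t$ of the linearly parametrized segment. As $\sqrt k$ is Lipschitz, the values of $k$ at corresponding points differ by at most $Ct\sqrt{f^*}\leq CL^2f^*$. The factor $(1+|\nabla u|^2)^2$ varies by at most $CL$ on $S$. Thus (i) follows from Lemma \ref{poly}.

Let $f(z^*)=f^*$. For $z\in S^{(1/4)}$ and $0\leq\sigma\leq\frac13$, the point $(1-\sigma)z+\sigma z^*$ lies in $S^{(1/2)}$. By (i) and the equivalence of norms on polynomials of degree at most $m$,
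$$\int_0^{1/3}f\big((1-\sigma)z+\sigma z^*\big)\,d\sigma\geq cf^*$$
if $r_0$ is small. Integrating in $z$ gives $\int_{S^{(1/2)}}f\geq c|S|f^*$, and (\ref{grad}) yields the upper bound in (ii). Finally, (iii) follows from (ii) and (\ref{alex}).
\end{proof}

\begin{lem}\label{decay}
There are $t_0,\beta>0$ such that, over every tangent plane and for $t\leq t_0$, the set $S_t=\{u<t\}$ is a section of diameter at most $r_0$, and
\begin{equation}\label{nested}
(1+c)S_{t/2}\subset S_t,\qquad \diam S_t\leq Ct^\beta.
\end{equation}
If $g$ is of type $m$, we may take $\beta=1/(m+2)$.
\end{lem}

\begin{proof}
Suppose there is no $t_0$ for which the sets $S_{t_0}$ are uniformly small. Then a limit of the surfaces $X_\ep(S^2)$ meets one of its tangent planes in a convex set $\mathcal F$ containing a segment. We exclude this by Caffarelli's argument \cite{C}. Put the origin at an exposed point of $\mathcal F$, and choose a linear function $l$ which is negative on $\mathcal F\setminus\{0\}$. Fix $\delta>0$ so small that $\mathcal F\cap\{l\geq-\delta\}$ has diameter less than $r_0/2$ and contains a point where $l=-\delta/2$.

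For the limit graph and $\tau\to0$, consider the section $\{u<\tau(l+\delta)\}$. Its diameter is less than $r_0$. On it, $\sup l=o(1)$ and $\osc l\geq\delta/2$. Its depth is $\tau\delta(1+o(1))$, while $\tau(l+\delta)-u=\tau\delta$ at the origin. Applying Lemma \ref{section}(iii) to the approximating graphs gives $\sup l\geq c\osc l$, a contradiction.

The inclusion in (\ref{nested}) now follows from Lemma \ref{section}(iii), and the diameter bound follows by iteration. Suppose $g$ is of type $m$, and let $L=\diam S_t$. Lemma \ref{poly}, applied to the geodesic joining the ends of a diameter, gives $f^*\geq cL^m$. Since $S_t\supset B_{c\sqrt t}$, we have $|S_t|\geq cL\sqrt t$. So Lemma \ref{section}(ii) gives $L^{m+2}\leq Ct$.
\end{proof}

\section{Solution of the Weyl Problem in $C^{2,\gamma}$}

We come to part (a) of Theorem \ref{main}. What we need about the model equation is contained in the next lemma, whose proof is given at the end of the section.

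\begin{lem}\label{liouville}
Let $P\geq0$ be a nonzero polynomial of degree $n$, and let $v$ be a distributional solution of $v_{yy}+P(y)v_{pp}=0$ on $\R^2$. Then $v$ is smooth. It is constant in each of the following cases:

{\rm (i)} $v\geq0$;

{\rm (ii)} $|v|\leq C(1+p^2+|y|^{n+2})^\alpha$ for some $0<\alpha<1/(n+2)$.
\end{lem}

For $z$ on the surface $X_\ep(S^2)$, let $\bS(z)$ be the second fundamental form, extended by zero on the normal to a symmetric $3\times3$ matrix. Let $h(z,z')$ be the distance from $z'$ to the tangent plane at $z$.

\begin{theo}\label{estimate}
Let $0<\alpha<\min\{\beta,1/(m+2)\}$. Then
$$|\bS(z')-\bS(z)|\leq C\,h(z,z')^\alpha$$
for all $z,z'\in X_\ep(S^2)$, with $C$ independent of $\ep$.
\end{theo}

\begin{proof}
For each $\ep>0$ the best constant is finite, since the surface is smooth with positive curvature. Suppose that the best constants $\mathcal K_j$ tend to infinity along a sequence of surfaces. Choose $z_j,z_j'$ such that
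$$|\bS(z_j')-\bS(z_j)|\geq\tfrac12\omega_j,\qquad t_j:=h(z_j,z_j'),\qquad\omega_j:=\mathcal K_jt_j^\alpha,$$
in the operator norm. As $\bS$ is bounded, $t_j\to0$. Write the surface as the graph of $u_j$ over the tangent plane at $z_j$, and put $L_j=\diam S_{t_j}$. Since $\alpha<\beta$, Lemma \ref{decay} gives
\begin{equation}\label{small}
L_j=o(\omega_j).
\end{equation}
On the graph, $\bS=D^2u_j\oplus0+O(|\nabla u_j|)$. So after rotating the horizontal coordinates we may assume that the values of $\partial_x^2u_j$ at $z_j$ and $z_j'$ differ by at least $\omega_j/4$.

\smallskip
\emph{Rescaling.} By John's lemma and Lemma \ref{section}(iii), there is a linear map $T_j$ with $B_c\subset T_j^{-1}S_{t_j}\subset B_C$. After composing with a rotation, it has the form
$$T_j(\xi,\eta)=(a_j\xi+b_j\eta,\ d_j\eta),\qquad 0<a_j,|d_j|\leq CL_j.$$
Set
$$U_j=\frac{u_j\circ T_j}{t_j},\qquad q_j=\partial_\xi^2U_j=\frac{a_j^2}{t_j}\,(\partial_x^2u_j)\circ T_j,\qquad\theta_j=\frac{a_j^2\omega_j}{t_j}.$$
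By (\ref{nested}), every compact set lies in $T_j^{-1}S_{Rt_j}$ for some $R$ and all large $j$. After passing to a subsequence, $U_j$ therefore converges locally uniformly to a convex function $U\geq0$ on $\R^2$.

The distance from a point of a graph to a tangent plane is at most the vertical distance. So the definition of $\mathcal K_j$ and (\ref{small}) give, uniformly for $Z,Z'$ in a compact set,
\begin{equation}\label{modulus}
|q_j(Z')-q_j(Z)|\leq\theta_j\Big[\big(U_j(Z')-U_j(Z)-\nabla U_j(Z)\cdot(Z'-Z)\big)^\alpha+o(1)\Big].
\end{equation}
The bracket is at most $C|Z-Z'|^\alpha+o(1)$. We also have points $Z_j'\in\overline B_C$ with
\begin{equation}\label{gap}
|q_j(Z_j')-q_j(0)|\geq\theta_j/4.
\end{equation}
As $q_j\geq0$, it is at least $\theta_j/4$ at one of these two points. By (\ref{modulus}) it is at least $\theta_j/8$ on a ball of fixed radius. Since $U_j$ is locally bounded, we conclude that $\theta_j\leq C$. It follows from (\ref{modulus}) that $q_j$ converges locally uniformly, necessarily to $U_{\xi\xi}$.

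\smallskip
\emph{The right-hand side.} Let $f_j=\det D^2U_j=(a_jd_j/t_j)^2\,f\circ T_j$ and $P_j(\eta)=f_j(0,\eta)$. Lemma \ref{section}(ii), applied to the sections $S_{Rt_j}$, shows that $f_j$ is locally bounded. Because $\sqrt f$ is Lipschitz,
$$\big|\partial_\xi\sqrt{f_j}\big|\leq C\frac{a_j^2|d_j|}{t_j}\leq C\theta_j\frac{L_j}{\omega_j}=o(\theta_j).$$
Hence, locally uniformly,
\begin{equation}\label{onevar}
f_j(\xi,\eta)=P_j(\eta)+o(\theta_j).
\end{equation}
By Lemma \ref{section}(i), a subsequence of $P_j$ converges locally uniformly to a polynomial $P\geq0$ of degree $n\leq m$. The lower bound in Lemma \ref{section}(ii) shows that $P\neq0$. Thus $\det D^2U=P(\eta)$ in the Alexandroff sense.

\smallskip
\emph{The partial Legendre transform.} We check that $U$ is superlinear in $\xi$. Suppose that $U(\xi,0)/\xi\to A<\infty$ as $\xi\to+\infty$. By convexity, $U_\xi\leq A$ everywhere. Then $U-A\xi$ is bounded above on $[0,\infty)\times[-2,2]$, and it is $o(\xi)$ on $\eta=0$. Hence the subgradients of $U$ on $[0,R]\times[-1,1]$ have bounded first component and second component $o(R)$. Their image has area $o(R)$, whereas it must have area $R\int_{-1}^1P$. The same argument applies as $\xi\to-\infty$.

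So the partial Legendre transforms $W_j(p,\eta)$ of $U_j$ converge locally uniformly on $\R^2$ to the transform $W$ of $U$, and $\xi=\partial_pW_j$ is locally bounded. Put $V_j=\partial_p^2W_j=1/q_j$. These nonnegative functions have locally bounded integrals and converge weakly to $W_{pp}$. By (\ref{plt}),
\begin{equation}\label{Wj}
\partial_\eta^2W_j+f_jV_j=0.
\end{equation}
In the limit $W_{\eta\eta}+PW_{pp}=0$. The nonnegative distribution $W_{pp}$ solves the same equation, so by Lemma \ref{liouville}(i) it is a constant $V$. Since $U$ is finite, $V>0$. Thus $q_j\to1/V$ locally uniformly, and (\ref{gap}) forces $\theta_j\to0$.

The equation now gives $W=\frac12Vp^2+pA(\eta)+B(\eta)$, with $A$ affine and $B''=-VP$. In the variables $(p,\eta)$ we have
$$U=pW_p-W=\tfrac12Vp^2-B(\eta)\leq C(1+p^2+|\eta|^{n+2}).$$
Consider $v_j=(V_j-V_j(0))/\theta_j$. By (\ref{modulus}), a subsequence converges locally uniformly to a continuous function $v$ with $|v|\leq V^2U^\alpha$. By (\ref{gap}), $v$ is not constant. On the other hand, (\ref{onevar}) and (\ref{Wj}) give
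$$\partial_\eta^2W_j+P_j(\eta)V_j=o(\theta_j)$$
locally uniformly. Apply $\partial_p^2$ in the sense of distributions, divide by $\theta_j$, and pass to the limit. We obtain $v_{\eta\eta}+Pv_{pp}=0$, contradicting Lemma \ref{liouville}(ii).
\end{proof}

Since $h(z,z')\leq C|z-z'|^2$, Theorem \ref{estimate} bounds the second fundamental forms in $C^{2\alpha}$. The Gauss formula $\nabla^2X_\ep=\mathrm{II}\cdot N$ then bounds $X_\ep$ in $C^{2,2\alpha}$, after a translation. A subsequence converges as $\ep\to0$ to the convex solution of (\ref{weyl}). This proves Theorem \ref{main}(a), once the lemma is established.

\begin{proof}[Proof of Lemma \ref{liouville}]
Write $P=P_1^2+P_2^2$ with real polynomials $P_1,P_2$. The operator is the sum of the squares of $\partial_y$, $P_1\partial_p$ and $P_2\partial_p$. The brackets of these fields span at every point, so $v$ is smooth by H\"ormander's theorem \cite{H}.

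(i) The three fields generate a finite dimensional nilpotent Lie algebra of complete vector fields. They are therefore induced by left invariant fields on a connected nilpotent Lie group acting transitively on $\R^2$. Pulling back $v$ by an orbit map gives a nonnegative function on the group which is annihilated by the sum of the squares of a generating set of left invariant fields. Every such function is constant, by Varopoulos' scale invariant Harnack inequality \cite[Chapter IV]{VSC}.

(ii) We use the classical reflection argument. Fix $(p_0,y_0)$, and let $G''=P$, $G(y_0)=G'(y_0)=0$. Then $G\geq0$, and $G$ is comparable to $|y|^{n+2}$ at infinity. The function
$$\tilde v(\delta,y)=v(p_0+\delta,y)-v(p_0-\delta,y)$$
solves the equation and vanishes for $\delta=0$. On the region $\{0\leq\delta\leq R,\ G\leq R^2\}$ it is bounded by $CR^{2\alpha}$ for large $R$. The function
$$CR^{2\alpha-2}\big(G(y)+2R\delta-\delta^2\big)$$
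is a supersolution which dominates $\pm\tilde v$ on the boundary. The maximum principle holds because the coefficient of $\partial_y^2$ is $1$. So $|\tilde v(\delta,y_0)|\leq2CR^{2\alpha-1}\delta$, which tends to $0$ as $R\to\infty$. Hence $v$ depends only on $y$ and is affine. Its growth is sublinear, so it is constant.
\end{proof}

\section{Behavior Near an Isolated Zero of the Curvature}

We prove parts (b) and (c) of Theorem \ref{main} together. For small $d>0$ put $\Phi(d)=\exp(-|\log d|^{3/2})$. Near $y=0$ define
$$F_0(y)=y^m\ \text{ in case (b)},\qquad
F_0(y)=\begin{cases}e^{-1/y},&y>0,\\0,&y=0,\\ \Phi(-y),&y<0,\end{cases}\ \text{ in case (c)}.$$
Here $m\geq4$ is even. In case (c), $F_0$ is smooth and flat at $0$. For each fixed $\sigma>0$ we have
\begin{equation}\label{slow}
\Phi(\sigma d)=d^{o(1)}\Phi(d)\qquad\text{as }d\to0.
\end{equation}

\begin{lem}\label{family}
There is a path of metrics $g_s$ on $S^2$, $0\leq s\leq1$, continuous in $C^\infty$, whose curvature is positive except at a point $o$, where it vanishes. In case (b) the metrics are analytic and of type $m$. The graph functions $u=u_s$ over the tangent plane at $o$ have the following properties on a fixed disc $B_r$, uniformly in $s$.

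{\rm (i)} $u$ is even in $x$. Away from $0$ it is smooth and $D^2u>0$. It depends continuously on $s$ in $C^1(B_r)$ and in $C^2_{\rm loc}(B_r\setminus\{0\})$.

{\rm (ii)} With $F(y)=k(0,y)$ and a constant $\lambda=\lambda_s\in[c,C]$,
$$\lambda x^2+F(y)\leq f\leq2\big(\lambda x^2+F(y)\big),\qquad|k_x|\leq C|x|.$$

{\rm (iii)} In case (b), $cy^m\leq F(y)\leq Cy^m$. In case (c), $F(y)\leq e^{-1/\sqrt y}$ for $y>0$, and $c\,\Phi(cd)\leq F(-d)\leq C\Phi(Cd)$ for $d>0$.

{\rm (iv)} $u_0$ and $u_1$ are smooth, $\partial_x^2u_0(0)>0$, and $\partial_x^2u_1(0)=0$.
\end{lem}

\begin{proof}
Let $G_0''=F_0$ with $G_0(0)=G_0'(0)=0$, and set
$$\varphi_0=\tfrac12x^2+x^2y^2+G_0(y),\qquad\varphi_1=\tfrac12y^2+x^4+x^2F_0(y).$$
Their Hessian determinants are
$$(1+2y^2)(2x^2+F_0)-16x^2y^2,\qquad(12x^2+2F_0)(1+x^2F_0'')-4x^2F_0'^2.$$
So $D^2\varphi_i>0$ on a small punctured disc.

We close up these graphs. In case (b) let $\Theta=\Lambda(x^2+y^2+z^2)^{m+2}$. In case (c) let $\Theta\geq0$ be a smooth radial convex function on $\R^3$ which vanishes near $0$ and has positive definite Hessian wherever it is positive. In both cases we arrange that $\Theta>|z|$ on the boundary of a small ball. Inside this ball, $\{\varphi_i+\Theta=z\}$ is a closed convex surface. It is symmetric under $x\mapsto-x$, has positive curvature except at the origin, and is analytic in case (b).

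Uniformize the two surfaces. Their metrics become $e^{2\phi_i}g_{S^2}$, where $g_{S^2}$ is the round metric. By a M\"obius transformation we arrange that, in a stereographic coordinate $\xi+\sqrt{-1}\,\eta$, the origin is $o=0$, the symmetry is $\xi\mapsto-\xi$, and the positive $y$-axis corresponds to the positive $\eta$-axis. Put
$$g_s=e^{2(1-s)\phi_0+2s\phi_1}g_{S^2}.$$
The curvature form $K_s\,dA_s$ is affine in $s$. Hence $K_s>0$ away from $o$, $K_s$ is even in $\xi$, and $\partial_\xi^2K_s(o)>0$. Moreover $K_s(0,\eta)$ obeys bounds of the form stated in (iii), with $Ce^{-c/\eta}$ in place of $e^{-1/\sqrt\eta}$. In case (b), $g_s$ is analytic and $K_s$ is comparable to $\xi^2+\eta^m$, so $g_s$ is of type $m$.

Position the embeddings so that the $x$- and $y$-axes point along $\partial_\xi$ and $\partial_\eta$ at $o$. By uniqueness, the symmetry is induced by $x\mapsto-x$, and (iv) holds. Uniqueness and the uniform $C^{1,1}$ bound give continuity in $C^1$. Away from $0$, equation (\ref{ma}) is uniformly elliptic with Lipschitz right-hand side, so the interior $C^{2,\alpha}$ estimate gives continuity in $C^2_{\rm loc}$. This proves (i).

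The coordinate change $(x,y)\mapsto(\xi,\eta)$ is uniformly $C^{1,1}$ and commutes with the symmetry. So $\xi=({\rm const}+o(1))x$ and $\eta(x,y)=\eta(0,y)+O(x^2)$ near $0$. Since $\nabla K_s(o)=0$, it follows that
$$k=F(y)+(\lambda'+o(1))x^2$$
with $c\leq\lambda'\leq C$. Take $\lambda=\frac34\lambda'$ and $r$ small. The bound on $k_x$ holds because $k$ is $C^{1,1}$ and even in $x$. This gives (ii), and (iii) follows because $\eta(0,y)$ is comparable to $y$.
\end{proof}

\begin{theo}\label{threshold}
In case (c), some $u_s$ is not of class $C^2$. In case (b), if $m$ is sufficiently large, some $u_s$ is not of class $C^{2,\gamma}$ for any $\gamma>2/m$.
\end{theo}

The proof is by contradiction. Until it is complete, we assume that every $u_s$ is $C^2$, and in case (b) that it is $C^{2,\gamma}$ for some $\gamma=\gamma_s>2/m$. Let
$$I=\{s\in[0,1]:\partial_x^2u_s(0)>0\}.$$
Then $0\in I$ and $1\notin I$. We show that $I$ is open and closed.

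\medskip
Let $x=x(p,y)=u^*_p$, defined for $0\leq p\leq p_0$ and small $|y|$, with $p_0$ independent of $s$. It is continuous, smooth for $p>0$, and zero for $p=0$. In these variables $f=k(x,y)(1+p^2+(u^*_y)^2)^2$. Differentiating (\ref{plt}) in $p$ gives
$$x_{yy}+fx_{pp}=-(1+|\nabla u|^2)^2k_x\,x_p^2-4fx_p\,\frac{p+u^*_yx_y}{1+|\nabla u|^2}.$$
Here $fx_p=f/u_{xx}\leq u_{yy}\leq C$. By Lemma \ref{family}(ii), there is a constant $C_0$ such that
\begin{equation}\label{xeq}
x_{yy}+fx_{pp}\geq-C_0\big(x\,x_p^2+p+|x_y|\big)\qquad\text{for }p>0.
\end{equation}

\begin{lem}\label{strip}
Let $\mu\geq1$ be a $C^2$ function of $y$ with $\mu''<-2C_0(\mu^3+|\mu'|)$, and let $\rho\geq0$. If $x\leq(p+\rho)\mu(y)$ on the boundary of a rectangle $[0,p_1]\times[y_1,y_2]$, then the same holds inside.
\end{lem}

\begin{proof}
Otherwise there is a least $\rho'>\rho$ with $x\leq(p+\rho')\mu$ in the rectangle, and equality holds at an interior point. At that point the left side of (\ref{xeq}) is at most $(p+\rho')\mu''$. The right side is at least $-2C_0(p+\rho')(\mu^3+|\mu'|)$. This is a contradiction.
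\end{proof}

\begin{lem}\label{open}
The set $I$ is open.
\end{lem}

\begin{proof}
Let $s_0\in I$. For $s=s_0$ there is $A\geq1$ such that $x_p\leq A$ on $[0,p_1]\times[-L,L]$ for all small $p_1$ and $L$. Choose $L$ so small that $\mu=2A(2-y^2/L^2)$ is admissible in Lemma \ref{strip}. By Lemma \ref{family}(i), for $s$ near $s_0$ we have $x\leq2Ap$ on the boundary of the rectangle. Hence $x(p,0)\leq4Ap$, and $u_{xx}(0)\geq1/(4A)$.
\end{proof}

Closedness rests on a uniform bound for
$$G(y):=u(0,y)=\min_xu(x,y).$$
We first record a consequence of $f\geq\lambda x^2$. Suppose that $u\leq h$ at $(\pm a,y')$ and at $(0,y'')$, where $|y'-y''|\geq L$. Then $0\leq u\leq h$ on the triangle with these vertices, and (\ref{grad}) gives
\begin{equation}\label{triangle}
\lambda a^4L^2\leq C_1h^2,
\end{equation}
with $C_1$ an absolute constant.

\begin{lem}\label{axis}
Let $E(y)=e^{-1/\sqrt y}$ in case (c). In case (b), let $m$ be sufficiently large and let $E(y)=C_2y^{m+1}$, with $C_2$ large. There is $y_0>0$ such that $G\leq E$ on $(0,y_0]$ for every $s\in\overline I$.
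\end{lem}

\begin{proof}
By continuity we may take $s\in I$. Suppose that $h:=G(Y)>E(Y)$ for some $Y\leq y_0$. The convex set $\Omega=\{u<hy/Y\}$ lies in $\{0<y<Y\}$. Apply (\ref{triangle}) with third vertex $(0,0)$ or $(0,Y)$. It shows that $\Omega\subset[-a,a]\times[0,Y]$, where $\lambda a^4Y^2=4C_1h^2$. As $h\leq CY^2$, this rectangle lies in $B_r$ if $y_0$ is small.

Rescale the rectangle to $[-1,1]\times[0,1]$ and divide $u$ by $h$. The new Hessian determinant is at most
$$2\Big(\lambda a^2+\max_{[0,Y]}F\Big)\frac{a^2Y^2}{h^2}\leq8C_1+\frac{CY}{h}\max_{[0,Y]}F\leq8C_1+1,$$
provided that $y_0$ is small in case (c) and $C_2$ is large in case (b). Define $Y_1>0$ by $G(Y_1)=h/2$. By convexity $Y/2\leq Y_1<Y$. Estimate (\ref{alex}) for $u-hy/Y$ at $(0,Y_1)$ gives
$$\Big(\frac{Y_1}{Y}-\frac12\Big)^2\leq C\Big(1-\frac{Y_1}Y\Big)$$
with an absolute constant $C$. So $Y_1\leq(1-c_1)Y$, where $c_1>0$ is absolute.

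In case (c), take $y_0$ small. In case (b), take $m$ with $(1-c_1)^{m+1}\leq\frac12$. Then $E(Y_1)\leq\frac12E(Y)<G(Y_1)$. Iterating, we find $Y_j\to0$ with $G(Y_j)>E(Y_j)$.

But $s\in I$, so $u_{xx}$ is bounded below near $0$. On the axis $u_{xy}=0$, and therefore $G''=f/u_{xx}=O(F)$. Thus $G=o(E)$ as $y\downarrow0$, a contradiction.
\end{proof}

The last ingredient concerns case (c), and is the only place where the lower bound for $F$ on the negative axis is used. We postpone its proof.

\begin{prop}\label{lower}
In case (c), suppose that $G(y)\leq e^{-1/\sqrt y}$ on $(0,y_0]$. Then $u_{xx}(0,-2^{-j})$ is bounded below by a positive constant as $j\to\infty$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{threshold}]
Let $s\in\overline I$. In case (c), Lemma \ref{axis} and Proposition \ref{lower} give $u_{xx}(0)>0$, since $u$ is $C^2$.

In case (b), let $a>0$ be small, and put $h=u(a,0)$ and $Y=(h/C_2)^{1/(m+1)}$. By Lemma \ref{axis}, $G(Y)\leq h$. So (\ref{triangle}) gives $a^2Y\leq Ch$, that is,
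$$u(a,0)\geq c\,a^{2+2/m}.$$
Since $u\in C^{2,\gamma}$ with $\gamma>2/m$, this again forces $u_{xx}(0)>0$.

So $I$ is closed. It is open by Lemma \ref{open}, contains $0$, and does not contain $1$. This is impossible.
\end{proof}

Part (b) of Theorem \ref{main} follows at once. For part (c) it remains to see that a $C^2$ isometric immersion of $g_s$ is a convex embedding, and is therefore congruent to $X$.

Gauss's theorem holds for $C^2$ immersions of a smooth metric \cite{HW}. So the Gauss map $N$ has Jacobian $K$, and has degree one by the Gauss-Bonnet theorem. Every direction other than $N(o)$ then has exactly one preimage. Consequently, for a direction other than $\pm N(o)$, the only critical points of the height function are its maximum and its minimum. By continuity, the surface lies on one side of each of its tangent planes. The immersion is thus a local homeomorphism into the boundary of its convex hull, which is a sphere, and so it is a homeomorphism onto that boundary.

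\medskip
We now prove Proposition \ref{lower}. Fix $N_0\geq1$ with $x(p_0,y)\leq N_0p_0$ for all small $|y|$. For small $d>0$ define
$$\mathcal N(d)=\max\Big\{N_0,\ \sup_{0<p\leq p_0}\frac{x(p,-d)}{p}\Big\},\qquad
p_d=\frac d2\Big(\min_{[-3d/2,-d/2]}F\Big)^{1/2}.$$
By (\ref{slow}) and Lemma \ref{family}(iii), $p_d=d^{1+o(1)}\sqrt{\Phi(d)}$. The next lemma uses the ellipticity of (\ref{xeq}) near $y=-d$ to remove an additive error.

\begin{lem}\label{local}
Let $d$ be small, $A\geq N_0$, $b\geq0$, and $A+b/p_d\leq d^{-1/4}$. If $x\leq Ap+b$ on $[0,p_0]\times[-3d/2,-d/2]$, then
$$\mathcal N(d)\leq A+4b/p_d+2d.$$
\end{lem}

\begin{proof}
For $p\geq p_d$ the required bound on $x(p,-d)/p$ is immediate. On the rectangle $[0,p_d]\times[-3d/2,-d/2]$, put $B=2b+d\,p_d$ and
$$\chi=Ap+B\Big(\frac{2p}{p_d}-\frac{p^2}{p_d^2}+\frac{2(y+d)^2}{d^2}\Big).$$
Then $x\leq\chi$ on the boundary. Suppose that $x-\chi$ has an interior maximum. Since $f\geq F\geq4p_d^2/d^2$, at that point
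$$x_{yy}+fx_{pp}\leq\frac{4B}{d^2}-\frac{8B}{d^2}=-\frac{4B}{d^2}.$$
At the same point $x\leq d^{-1/4}p_d$, $0\leq x_p\leq5d^{-1/4}$ and $|x_y|\leq2B/d$. So (\ref{xeq}) gives
$$\frac{4B}{d^2}\leq C_0\Big(26\,d^{-3/4}p_d+\frac{2B}d\Big).$$
As $B\geq d\,p_d$, this fails for small $d$. Hence $x\leq\chi$, and $x(p,-d)\leq(A+2B/p_d)p$ for $p\leq p_d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $d$ be small, and set
$$Y=d^{1/20},\qquad\rho=\exp\big(-\tfrac12d^{-1/40}\big).$$
Then $G\leq\rho^2$ on $[0,Y]$. Also $\rho=O(d^n\Phi(d))$ for every $n$.

For $|y|\leq Y/2$ and $x=x(p,y)$, convexity gives $u(x,y)\leq G(y)+px$. Applying (\ref{triangle}) with third vertex $(0,Y)$, we get $x^2Y\leq C(G(y)+\rho^2+px)$. Therefore
\begin{equation}\label{crude}
x(p,y)\leq\frac CY\Big(p+\rho+\sqrt{G(y)}\Big),\qquad|y|\leq Y/2.
\end{equation}

\smallskip
\emph{A first bound for $\mathcal N$.} We claim that $h:=G(-2d)$ satisfies
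\begin{equation}\label{Gbound}
h\leq d^{2-o(1)}\Phi(d)/Y.
\end{equation}
This is clear if $h\leq\rho^2$. Otherwise consider the convex set
$$\Omega=\{u<h(2d-y)/(4d)\}.$$
It contains $0$ and lies in $\{|y|<2d\}$, and $u\leq h$ on it. By (\ref{triangle}), with third vertex $(0,Y)$, we have $x^2\leq Ch/Y$ on $\Omega$. The function $u-h(2d-y)/(4d)$ equals $-h/2$ at $0$. So (\ref{alex2}) gives
$$h^2\leq C\,\frac hY\,d^2\Big(\frac hY+d^{-o(1)}\Phi(d)\Big).$$
Since $d/Y\to0$, the claim follows.

By (\ref{crude}) and (\ref{Gbound}), Lemma \ref{local} applies with $A=C/Y$ and $b\leq d^{-o(1)}Y^{-3/2}p_d$. As $Y^{-3/2}=d^{-3/40}$, we obtain
\begin{equation}\label{first}
\mathcal N(d)\leq d^{-1/8}
\end{equation}
for all small $d$.

\smallskip
\emph{The change from $d$ to $d/2$.} On the interval $[-d,d^{1/4}]$ let
$$\mu(y)=\mathcal N(d)+d^{-3/8}(y+d)-\tfrac14d^{-5/8}(y+d)^2.$$
Using (\ref{first}), we find
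$$1\leq\mu\leq3d^{-1/8},\qquad0\leq\mu'\leq d^{-3/8},\qquad\mu''=-\tfrac12d^{-5/8}.$$
So $\mu$ is admissible in Lemma \ref{strip} for small $d$.

We check that $x\leq(p+2\rho)\mu$ on the boundary of $[0,p_0]\times[-d,d^{1/4}]$. On the sides $y=-d$, $p=0$ and $p=p_0$ this follows from the definition of $\mathcal N(d)$. On the side $y=d^{1/4}$ it follows from (\ref{crude}), because $\mu(d^{1/4})\geq\frac12d^{-1/8}\geq C/Y$. Lemma \ref{strip} now gives
$$x\leq(p+2\rho)\big(\mathcal N(d)+d^{5/8}\big)\qquad\text{for }-d\leq y\leq0.$$
Apply Lemma \ref{local} at $d/2$, with $A=\mathcal N(d)+d^{5/8}$ and $b=2\rho A$. Since $b/p_{d/2}\leq d$ for small $d$, the result is
$$\mathcal N(d/2)\leq\mathcal N(d)+d^{1/2}.$$
Summing over $d=2^{-j}$ shows that $\mathcal N(2^{-j})$ is bounded. Finally,
$$u_{xx}(0,-d)=\frac1{x_p(0,-d)}\geq\frac1{\mathcal N(d)}.$$
This proves the proposition and completes the proof of Theorem \ref{main}.
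\end{proof}

\end{document}
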